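\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,top=2.5cm,bottom=3cm,left=2.5cm,right=2.5cm]{geometry}

\title{Geodesics and admissible-path spaces of infinite type in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\xps}{\Omega_p^s}

\newtheorem{teo}{Theorem}
\newtheorem*{teoi}{Theorem}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{propo}[teo]{Proposition}
\theoremstyle{remark}
\newtheorem{example}{Example}

\begin{document}

\begin{abstract}
Let $\xps$ be the space of admissible paths with energy at most $s$ that join the origin $e$ of a Carnot group to a point $p$. For generic step-two data, Agrachev, Gentile and Lerario bounded by polynomials in $s$ both the total Betti number of $\xps$ and the number of families of geodesics in it. We show that in higher step neither quantity need be finite, even after discarding a null set of endpoints.

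We construct a Carnot group $G$ of rank two, an open set $U\subset G$ and an interval $I$ such that $\xps$ has uncountably many connected components for \emph{every} $p\in U$ and $s\in I$. Almost every $p\in U$ is joined to $e$ by infinitely many nondegenerate geodesics of bounded length that are strict local minimizers, and their energies are dense in $I$. In the powers of $G$, the Betti number of any prescribed degree can be infinite.
\end{abstract}

\maketitle

\section{Introduction}
Are two generic points joined by only finitely many geodesics of bounded length?

On a complete Riemannian manifold they are, and Morse theory starts from this fact. The energy $J$ has discrete critical values, its sublevel sets have the homotopy type of finite complexes, and one can ask how fast these complexes grow.

Agrachev, Gentile and Lerario \cite{AGL} proposed the same study in sub-Riemannian geometry, beginning with the infinitesimal models, the Carnot groups. Identify an admissible curve $\gamma:[0,1]\to G$ starting at the origin $e$ with its control in $L^2$, let $F(\gamma)=\gamma(1)$ be the \emph{End-point map}, and set:
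$$\Omega_p=F^{-1}(p),\qquad J(\gamma)=\frac12\int_0^1\|\dot\gamma\|^2,\qquad \xps=\Omega_p\cap\{J\le s\}.$$
By a \emph{geodesic} we mean a normal one, that is, a solution of $dJ=\lambda\,dF$. It is \emph{nondegenerate} if $dF$ is onto and the Hessian of $J|_{\Omega_p}$ is nondegenerate.

The space $\Omega_p$ is contractible, but its sublevel sets are not. The premise of \cite{AGL} is that their homology is typically of finite dimension. For a generic step-two group of corank $l$ and a generic vertical $p$, it is proved there that the total Betti number of $\xps$ is $O(s^{l-1})$, and that $\xps$ contains $O(s^l)$ families of geodesics. Contact structures are treated in \cite{LR}, and Morse theory at regular values of $F$ in \cite{BL}. For generic structures of rank at least three, singular curves are shown in \cite{ABL} to be invisible to the homotopy of the sublevel sets.

We prove that for general Carnot groups the finiteness on which this program rests is false, on an open set of endpoints.

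\begin{teoi}[The topology of $\xps$]
There are a Carnot group $G$ of rank two, a nonempty open set $U\subset G$ and a nonempty bounded open interval $I$ such that, for every $p\in U$ and every $s\in I$, the space $\xps$ has continuum many connected components.
\end{teoi}

This topology is detected by ordinary geodesics, so the opening question has a negative answer.

\begin{teoi}[The number of geodesics]
Almost every $p\in U$ is joined to $e$ by infinitely many nondegenerate geodesics that are strict local minima of $J|_{\Omega_p}$ and whose energies form a dense subset of $I$.
\end{teoi}

The phenomenon is not confined to degree zero.

\begin{teoi}[Higher Betti numbers]
Let $i\ge1$. In the Carnot group $G^{i+1}$ we have $b_i(\xps)=\infty$ for almost every $p\in U^{i+1}$ and every $s\in(i+1)I$.
\end{teoi}

A regular value of both $F$ and the exponential map is reached by finitely many geodesics of bounded energy. Hence the Sard conjecture necessarily fails in $G$. Counterexamples to that conjecture were found by Lerario, Rizzi and Tiberio \cite{LRT} and, in the equiregular case, by Wang and Zelenko \cite{WZ}. Their structures are smooth but not analytic. For our purposes an abundance of singular curves is only a precondition, since singular curves need not carry any topology. The curves we build are as visible as possible: each is a connected component of a sublevel set. The mechanism can be seen in a variant of Kupka's example \cite{Kupka}, which is also the model for \cite{LRT}.

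\begin{example}[Kupka's function with high walls]
Let $\phi\ge0$ be a polynomial whose only local minima are $\phi(0)=0$ and $\phi(1)=1$, separated by a maximum larger than $4$. On $\ell^2$ consider:
$$\mathcal A(x)=\sum_{n\ge1}(2/3)^n\phi(nx_n).$$
Every $z\in(0,2)$ has continuum many expansions $\sum\epsilon_n(2/3)^n$ with $\epsilon_n\in\{0,1\}$, see \cite{EJK}. Moving the $n$-th coordinate to the other well costs more than all the later coordinates can save. So each expansion gives a one-point component of $\{\mathcal A\le z\}$.
\end{example}

There are three obstacles to realizing this picture in a Carnot group.

First, the structure is polynomial, so infinitely many wells cannot be inserted by hand. We generate them with a homoclinic orbit of a polynomial equation $P=0$, and we make a weighted integral of $P^2$ one of the coordinates of $G$. The digits become the waiting times between homoclinic excursions. Polynomial equations were lifted to singular curves in \cite{Hakavuori}, and squared constraints produce the singular minimizers of \cite{Montgomery, CJM}.

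Second, an admissible curve can run backwards and thereby lower that integral. We show that this costs more length than is available. This step is in the spirit of \cite{Montgomery, LS}.

Third, the endpoint has many other coordinates, and all of them must be prescribed, together with the length. This is the main difficulty. We control some of them by a forcing term and the others by the waiting times. The effect of an excursion is described by a scattering map, a tool from Arnold diffusion \cite{DLS, GT}. We first treat the waiting times as real numbers. We then round them to integers one group at a time, absorbing each error in the later groups, much as in a blender \cite{BD}.

The step of $G$ is large and we do not compute it. The results make no assertion about globally minimizing curves.

\subsection{Structure of the paper}
Section \ref{sec:prel} introduces the equation and the group. Section \ref{sec:extremals} constructs a family of curves, called extremals, and shows that their endpoints and lengths fill an open set (Proposition \ref{open}). Section \ref{sec:paths} shows that each extremal is a component of a sublevel set. The three statements above are Theorems \ref{components}, \ref{geodesics} and \ref{betti}. Three auxiliary results are proved in the Appendix.

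\section{Preliminaries}\label{sec:prel}
\subsection{A third order equation}
For a function $u(\sigma)$ and a polynomial $f$ on $\R^3$ we write:
$$\xi=(\xi_0,\xi_1,\xi_2)=(u,\dot u,\ddot u),\qquad P=\dddot u-f(\xi),\qquad X(\xi)=(\xi_1,\xi_2,f(\xi)).$$
Thus $\dot\xi=X(\xi)+P\,\mathbf e_2$, where $\mathbf e_0,\mathbf e_1,\mathbf e_2$ is the standard basis. We fix $f$ as in the next lemma, proved in Appendix \ref{app:ode}.

\begin{lemma}\label{ode}
There is a polynomial $f$, whose top homogeneous part is a positive multiple of $|\xi|^d$ with $d\ge4$, such that:
\begin{itemize}
\item[(a)] $X$ has a periodic orbit $O$, of period $\tau$, with multipliers $0<\mu_-<1<\mu_+$ and $\mu_-\mu_+<1$;
\item[(b)] $O$ has a transverse homoclinic solution $\Gamma(\sigma)$, along which $c_0=\lim\int(u-\bar u)\,d\sigma\ne0$; here $\bar u$ is the mean of $u$ on $O$, and the limits of integration tend to $\pm\infty$ through crossing times of a section of $O$;
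\item[(c)] each of the two components of $W^u(O)\setminus O$ contains an orbit along which $\xi_2\to+\infty$.
\end{itemize}
\end{lemma}

Fix $q\in O$ and a small section $\Sigma$ through $q$. A \emph{turn} is a return to $\Sigma$ near $O$. An \emph{excursion} is a passage near a fixed arc of $\Gamma$ going from $\Sigma\cap W^u_{\rm loc}(O)$ to $\Sigma\cap W^s_{\rm loc}(O)$. By the Birkhoff--Smale theorem \cite{KH}, the solutions that stay close to $O\cup\Gamma$ form a hyperbolic set, and any sufficiently large numbers of turns between consecutive excursions can be prescribed. Along such a solution $\bar\xi$, the equation $\dot\eta=X'(\bar\xi)\eta$ preserves a splitting $E^s\oplus\R X\oplus E^u$, with uniform angles and a uniform exponential rate $\lambda>0$.

\begin{lemma}\label{linear}
For each $\mu\ge0$ there are $c,C>0$ with the following property. If $\dot\eta=A\eta+g$ on $[\sigma_*,S]\subset[1,\infty)$ and $\|A-X'(\bar\xi)\|_{L^1}\le c$, then:
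$$|\eta(\sigma)|\le C\sigma^\mu\Big(|\eta(\sigma_*)|+\|\sigma^{-\mu}g\|_{L^1}\Big)+Ce^{-\lambda(S-\sigma)}|\eta(S)|.$$
\end{lemma}
\begin{proof}
Let $w$ be the right-hand side with $C=1$. It is nondecreasing, and $e^{-\lambda(\sigma'-\sigma)}w(\sigma')\le Cw(\sigma)$ for $\sigma'\ge\sigma$. Treat $(A-X'(\bar\xi))\eta+g$ as a source. Integrate the component of $\eta$ in $E^s\oplus\R X$ from $\sigma_*$, and the component in $E^u$ from $S$. This gives $\sup|\eta|/w\le C+Cc\sup|\eta|/w$.
\end{proof}

\subsection{The Carnot group}
We fix an integer $k>4$ so large that:
\begin{equation}\label{constants}
(k-3)^2\ge m+2a+2,\qquad\textrm{where}\quad a=4k+5,\quad m=2ad+2,
\end{equation}
and we put $M=k(a+2)$. Throughout the paper $u$ and $y$ are related by:
$$t=1/\sigma,\qquad y(t)=t^au(1/t).$$
Then $u^{(j)}=t^{-a}(at-t^2\frac d{dt})^jy$. Conversely, $y^{(i)}$ is a linear combination of the $t^{a-i-j}u^{(j)}$ with $j\le i$. Writing $y_i$ for $y^{(i)}$, we see that
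$$V=\tfrac12\,(t^{ad}P)^2$$
is a polynomial in $t$ and in the $t^{2i}y_i$, $0\le i\le3$. At $t=0$ it reduces to a positive multiple of $y_0^{2d}$. Its only term that is not affine in $y_3$ is $\frac12t^{j_*}y_3^2$, for some $j_*$.

On $\R^{k+2}$, with coordinates $t,y_0,\dots,y_k$, let $D=\partial_t+\sum_{i<k}y_{i+1}\partial_{y_i}$. Give $t$ weight $1$ and $y_i$ weight $k+1-i$. The maps
\begin{equation}\label{translations}
t\mapsto t+c,\qquad y_i\mapsto y_i+Q^{(i)}(t)\qquad(c\in\R,\ Q\in\R[t],\ \deg Q\le k)
\end{equation}
form a simply transitive group preserving $D$ and $\partial_{y_k}$.

Let $\VV_0\subset\R[t,y_0,\dots,y_3]$ be spanned by the $t^jy_3^2$ with $j\le j_*$, and by the monomials of degree at most one in $y_3$ whose weight does not exceed the top weight in $V$. For a large integer $\bar\jmath$, to be chosen in Lemma \ref{transverse}, set:
$$\VV=\VV_0+\mathrm{span}\{t^jy_0\mid j\le\bar\jmath\}+\mathrm{span}\{t^j\mid j\le\bar\jmath+k\}.$$
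This space contains $V$, is spanned by monomials, and is invariant under \eqref{translations}. Each $W\in\VV$ is a linear function $z_W$ on $\VV^*$. On $\R^{k+2}\times\VV^*$ consider the vector fields:
$$X_1=D+\sum_{W}W\,\partial_{z_W},\qquad X_2=\partial_{y_k},$$
the sum being over the monomials of $\VV$. They are preserved by the simply transitive group generated by the translations of $\VV^*$ and by the maps \eqref{translations}, acting dually on $\VV^*$. They are homogeneous of degree $-1$ if the weight of $z_W$ is that of $W$ plus one. So they generate a Carnot group $G$ of rank two, namely their orbit through $e=0$. We declare $X_1,X_2$ orthonormal. The length of an admissible curve is then the Euclidean length of its projection to the $(t,y_k)$-plane.

\subsection{The End-point map}
Call $W$ \emph{exact} if $W=D\Theta$ with $\Theta\in\R[t,y_0,y_1,y_2]$. In that case $z_W=\Theta-\Theta(0)$ on $G$. The polynomials $V$ and $t^jy_0$, $j\ge0$, are independent modulo exact ones, as their Euler--Lagrange expressions show. Complete them, with finitely many $W_l\in\VV_0$, to a basis of $\VV_0+\R[t]y_0$ modulo exact polynomials. Write $z_j$ for $z_{t^jy_0}$. For large $\bar\jmath$ the functions
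\begin{equation}\label{coordinates}
t,\quad y_0,\dots,y_k,\quad z_V,\quad z_{W_l},\quad z_0,\dots,z_{\bar\jmath}
\end{equation}
embed $G$ as a closed submanifold of a Euclidean space $\R^{N-1}$.

A function $y\in C^{k+1}[0,T]$ whose $k$-jet vanishes at $0$ defines an admissible curve from $e$, its \emph{graph}. We regard the graph as a point of the path space by giving it constant speed. We denote by $E\in\R^N$ its endpoint together with its length. The components of $E$ are:
$$T,\qquad y^{(i)}(T),\qquad z_W=\int_0^TW\,dt,\qquad \ell=\int_0^T\sqrt{1+(y^{(k+1)})^2}\,dt.$$
Let $\mathcal F$ be the space of formal linear combinations of these components, with all the $z_j$, $j\ge0$, allowed. It is the union over $\bar\jmath$ of the spaces $(\R^N)^*$. Let $y_\Gamma$ correspond to the solution $\Gamma$, and let $\gamma_\Gamma$ be its graph over $[0,\frac12]$. The next lemma is proved in Appendix \ref{app:variation}.

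\begin{lemma}\label{corank}
Suppose that $\Lambda\in\mathcal F$ has zero derivative at $(T,y)=(\frac12,y_\Gamma)$ along all variations $\delta T\in\R$ and $\delta y\in C_c^\infty(0,1)$. Then $\Lambda$ is a multiple of $z_V$.
\end{lemma}

In particular, if we write $F=(F',z_V)$, then $F'$ is a submersion at $\gamma_\Gamma$.

\section{Extremals}\label{sec:extremals}
\subsection{The general structure of extremals}
Let $\nu(t)=\sum_{j=M}^{M'}\nu_jt^j$, with norm $|\nu|=\max_{[0,1]}|\nu/t^M|$. The degree $M'$ will be chosen with $\bar\jmath$, subject to $\bar\jmath\ge m+M'$. The action
\begin{equation}\label{action}
\mathcal A=\int_0^T\big(V-t^{m-a-2}\nu y\big)\,dt=\int_{1/T}^\infty\sigma^{-m}\big(\tfrac12P^2-\nu u\big)\,d\sigma
\end{equation}
is then a linear function of the endpoint. With $\pi\in\R^3$ and $\pi_2=P$, its Euler--Lagrange equation reads:
\begin{equation}\label{EL}
\dot\xi=X(\xi)+\pi_2\mathbf e_2,\qquad\dot\pi=-X'(\xi)^T\pi+mt\,\pi-\nu(t)\mathbf e_0,\qquad\dot t=-t^2.
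\end{equation}
The function $h=\pi\cdot X+\frac12\pi_2^2$ satisfies:
\begin{equation}\label{hdot}
\dot h=mt\,(h+\tfrac12\pi_2^2)-\nu\dot u.
\end{equation}

A \emph{tail} is a number $t>0$ together with positive real numbers $n_1,n_2,\dots$ Its \emph{ratios} $\x=(x_1,x_2,\dots)$ are:
$$x_i=\bar\sigma_i/\bar\sigma_{i-1},\qquad\bar\sigma_i=1/t+2\tau(n_1+\dots+n_i).$$
We always keep the ratios in a compact subinterval of $(1,\infty)$. We write $O(t^\infty)$ for a quantity that is uniformly $O(t^j)$ for every $j$.

An \emph{itinerary} is a sequence of integers $\n=(n_0,n_1,\dots)$, with $n_0$ large, such that $(1/(\tau n_0);n_1,n_2,\dots)$ is such a tail. Let $\xi_\n$ be the solution of $\dot\xi=X(\xi)$ that comes from $O$, starts an excursion at the same instant as $\Gamma$, and then makes $n_0+n_1$ turns, an excursion, $n_1+n_2$ turns, an excursion, and so on.

\begin{propo}\label{extremals}
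Let $\bar\xi$ be $\Gamma$ or $\xi_\n(\cdot+\theta)$, and let $|\nu|$, $|\theta|$, $1/n_0$ be small. Let $\Pi$ be the affine plane tangent to $W^u(O)$ at $\Gamma(1)$, and let $e^+$ span $E^u$ there. Then \eqref{EL} has a unique solution on $[1,\infty)$ with
$$\xi(1)\in\Pi,\qquad\pi(1)\cdot e^+=0,\qquad\sup\big(\sigma^{M-2}|\xi-\bar\xi|+\sigma^{M-1}|\pi|\big)\ \textrm{small}.$$
It is smooth in $\nu/t^M\in C[0,1]$, with bounds independent of $\bar\xi$. It is continuous in $\bar\xi$ for locally uniform convergence, and:
\begin{equation}\label{decay}
|\pi|\le C|\nu|\sigma^{1-M},\qquad|\xi-\bar\xi|\le C|\nu|\sigma^{2-M}+C|\bar\xi(1)-\Gamma(1)|e^{-\lambda\sigma}.
\end{equation}
\end{propo}
\begin{proof}
Put $\|g\|_\mu=\sup\sigma^\mu|g|$ and $\eta=\xi-\bar\xi$. The linearized problem is:
\begin{equation}\label{linearized}
\dot\eta=X'(\bar\xi)\eta+\pi_2\mathbf e_2+g_1,\qquad\dot\pi=-X'(\bar\xi)^T\pi+mt\,\pi+g_2.
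\end{equation}
Solve first for $\sigma^{-m}\pi$, using the dual splitting, and then for $\eta$. In each equation integrate the neutral and the expanding component from $+\infty$. The contracting component is fixed by the boundary condition at $1$. We get a unique solution, with $\|\eta\|_{M-2}+\|\pi\|_{M-1}$ bounded in terms of $\|g_1\|_{M-1}+\|g_2\|_M$ and the boundary data.

The nonlinear terms are $O(|\eta|^2)$ and $O(|\eta||\pi|)$. They are smooth maps between these spaces, because $M\ge3$. So the implicit function theorem applies, uniformly in $\bar\xi$. For $\nu=0$ we have $\pi=0$, and $\xi$ is on the strong stable fiber of $\bar\xi$. This gives \eqref{decay}. Continuity in $\bar\xi$ follows from uniqueness.
\end{proof}

All derivatives of $u$ are polynomials in $(t,\xi,\pi)$, so $y^{(i)}=O(t^{a-2i})$. Hence $y$, extended by zero to $t\le0$, is of class $C^{2k+2}$. For $T$ near $\frac12$ we call its graph over $[0,T]$ an \emph{extremal}. We write $E(\n,\theta,T,\nu)$, or $E_\Gamma(T,\nu)$ if $\bar\xi=\Gamma$, for its endpoint and length. By Proposition \ref{extremals} and dominated convergence, $E$ is continuous for the product topology on itineraries. Its second derivatives in $(T,\nu)$ are uniformly bounded, so:
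\begin{equation}\label{C1}
E(\n,\theta,\cdot,\cdot)\to E_\Gamma\quad\textrm{in $C^1$, as $n_0\to\infty$ and $\theta\to0$}.
\end{equation}
We denote by $B(\nu)$ the differential of $E_\Gamma$ at $(\frac12,\nu)$.

\subsection{Asymptotics of the tails}
The $i$-th \emph{quiet time} $\sigma_i$ of an extremal is the instant at which it crosses $\Sigma$ after the first $n_i$ of its $n_i+n_{i+1}$ consecutive turns. Adjoin to \eqref{EL} a variable $Z\in\R^N$ that accumulates, in the time $\sigma$, the integrals among the components of $E$. The other components of $Z$ are constant. Note that $\dot Z$ is $t^2$ times a smooth function of $(t,\xi,\pi,\nu)$.

In the next statement, proved in Appendix \ref{app:scattering}, $O_j$ denotes a smooth function of $(t,h,\nu)$ vanishing to order $j$ at $t=h=0$.

\begin{propo}\label{scattering}
There are a vector field $Y$, with flow $\phi$, and a map $\mathcal S$, in the variables $(t,h,Z)$ and of the form
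$$Y=t^2(-\tau+O_1)\,\partial_t+t(m\tau h+O_2)\,\partial_h+t^2O_0\,\partial_Z,\qquad\mathcal S=\mathrm{id}+tO_1,$$
with the following properties, all up to errors $O(t^\infty)$.
\begin{itemize}
\item[(a)] Along an extremal, the value of $(t,h,Z)$ at $\sigma_i$ is the image of its value at $\sigma_{i-1}$ under $\phi^{n_i}\circ\mathcal S\circ\phi^{n_i}$.
\item[(b)] At a quiet time, $(\xi,\pi)$ is a fixed smooth function of $(t,h,\nu)$.
\item[(c)] For $\nu=0$ the set $\{h=0\}$ is invariant. On it $\phi^n$ adds $n\tau$ to $1/t$, and $\mathcal S$ adds a constant $\tau'$ to $1/t$.
\end{itemize}
\end{propo}

The map $\phi^n\circ\mathcal S\circ\phi^n$ makes sense for real $n$. Given a tail with $t$ small, we look for a \emph{model orbit}:
$$(t_i,h_i,Z_i)=\phi^{n_i}\circ\mathcal S\circ\phi^{n_i}(t_{i-1},h_{i-1},Z_{i-1}),\qquad t_i=(1+w_i)/\bar\sigma_i,\qquad w_0=0,\quad Z_0=0.$$
In the $i$-th step, multiply the variable $t$ by $\bar\sigma_{i-1}$ and divide the time of the flow by $\bar\sigma_{i-1}$. By the form of $Y$ and $\mathcal S$, the quantities $w_i$, $h_i$ and $\bar\sigma_{i-1}(Z_i-Z_{i-1})$ become smooth functions of $(1/\bar\sigma_{i-1},x_i,\nu,w_{i-1},h_{i-1})$, also where the first argument vanishes. There $w=h=0$ is a fixed point, with linearization:
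$$w_i=x_i^{-1}w_{i-1}+O(1)\,h_{i-1},\qquad h_i=x_i^m\,h_{i-1}.$$
This recursion is hyperbolic: one solves for $h$ backwards and for $w$ forwards. By the implicit function theorem in the space of sequences tending to zero, there is a unique small solution $(w_i,h_i)$, and it has size $O(t)$. Moreover, a small sequence satisfying the recursion up to errors $\delta$ is within $C\delta$ of it. We set:
$$\HH=h_0,\qquad\ZZ=\lim Z_i.$$

These are smooth functions of $(t,\nu,\x)$ up to $t=0$, with bounded derivatives when $\x$ is given the supremum norm. By uniqueness they are also continuous for the product topology on $\x$. We call a function with these two properties \emph{tame}. The operator $\partial_i=\partial/\partial n_i$ is $t$ times a smooth vector field in $\x$. The operators $\partial_t,\partial_\nu,\partial_i$ preserve tameness, since derivatives are uniform limits of difference quotients. By the \emph{Taylor coefficients} of a tame function we mean those in $t$, at $t=0$, with $(\nu,\x)$ fixed. They are continuous for the product topology.

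The $j$-th \emph{shift} of a tail is $(t_j;n_{j+1},n_{j+2},\dots)$, with $t_j$ taken from the model orbit. Its ratios are $x_{j+i}+O(w_j)$, and its model orbit is the rest of the original one. Composition with a shift preserves tameness.

Along an extremal, $\sigma_i-\sigma_{i-1}=2\tau n_i+O(1)$ and $h=O(t^2)$. So Proposition \ref{scattering}(a) gives:
\begin{equation}\label{truetail}
h(\sigma_i)=\HH+O(t^\infty),\qquad Z(\infty)-Z(\sigma_i)=\ZZ+O(t^\infty),
\end{equation}
where $t=1/\sigma_i$ and $\HH,\ZZ$ are evaluated on the tail $(t;n_{i+1},n_{i+2},\dots)$.

\begin{lemma}\label{replace}
In this situation, let $\n'$ be an itinerary that agrees with $\n$ up to the index $i$. Let $\HH',\ZZ'$ refer to the tail $(t;n'_{i+1},\dots)$. If $\HH'=\HH$, there is $\theta'=\theta+O(t)$ such that:
$$E(\n',\theta',T,\nu)-E(\n,\theta,T,\nu)=\ZZ'-\ZZ+O(t^\infty).$$
\end{lemma}
\begin{proof}
The solutions $\xi_\n$ and $\xi_{\n'}$ differ by $O(t^\infty)$ on $[1,\sigma_i+2]$. By \eqref{decay} and the intermediate value theorem, the new extremal has the same quiet time $\sigma_i$ for some $\theta'=\theta+O(|\nu|t^{M-2})+O(t^\infty)$. By \eqref{truetail} and Proposition \ref{scattering}(b), the two solutions of \eqref{EL} then differ by $O(t^\infty)$ on $[\sigma_i,\sigma_i+1]$.

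Cut off their difference on this interval. The result satisfies homogeneous boundary conditions at $1$. It solves a linear system that is a small perturbation of \eqref{linearized} in the weighted norms, with a source $O(t^\infty)$. Hence the two solutions differ by $O(t^\infty)$ on all of $[1,\sigma_i]$. The contribution of $[\sigma_i,\infty)$ to $E$ is given by \eqref{truetail}.
\end{proof}

Two of the coordinates $z_j=\int\sigma^{-j-a-2}u\,d\sigma$ play a special role:
$$\Lambda_0=\int\sigma^{-m-M}u\,d\sigma,\qquad\Lambda_1=\int\sigma^{-m-M-1}u\,d\sigma.$$
Write $\ZZ^0$ for $\ZZ$ at $\nu=0$, and put $\varsigma_l=\bar\sigma_{l-1}+\tau n_l+(l-1)\tau'$.

\begin{lemma}\label{expansions}
\begin{itemize}
\item[(a)] There are smooth $\R^N$-valued functions $g_0$ and $g=O(t^2)$ such that $\ZZ^0=g_0(t)+\sum_{l\ge1}g(1/\varsigma_l)+O(t^\infty)$. The leading term of $z_j(g)$ is $c_0t^{j+a+2}$.
\item[(b)] $\partial_i\HH=\nu_M\,c_i(\x)\,t^{M+2}+O(t^{M+3})$, where $c_i$ never vanishes.
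\item[(c)] For $\nu=\epsilon t^M$, the Taylor coefficients of $t^m\partial_i\HH-\epsilon(m+M)\Lambda_1(\partial_i\ZZ^0)$ and of $z_V(\partial_i\ZZ)$ are $O(\epsilon^2)$.
\end{itemize}
\end{lemma}
\begin{proof}
Tails of extremals accumulate at every point of $\{t=0\}$. So an expansion of a tame function may be checked on extremals, through \eqref{truetail}, and then differentiated.

(a) Choose $g_0=O(t)$ so that $Z+g_0(t)$ is constant along $Y$ on $\{h=0\}$, and let $g$ be its jump under $\mathcal S$. The formula for $\ZZ^0$ follows from Proposition \ref{scattering}(c). If $\Lambda(g)$ has leading term $ct^j$, it gives:
\begin{equation}\label{leading}
\Lambda(\partial_i\ZZ^0)=-jc\tau\Big(\varsigma_i^{-j-1}+2\sum_{l>i}\varsigma_l^{-j-1}\Big)+O(t^{j+2}).
\end{equation}
Now consider an extremal with $\nu=0$, and let $\#(\sigma)$ be the number of $\varsigma_l$ below $\sigma$. Up to $O(t^\infty)$, the primitive of $u-\bar u$ vanishing at $1/t$ is the sum of $c_0\#(\sigma)$, a fixed constant, and the derivative of a function that is $O(1+\#(\sigma))$. Two integrations by parts give:
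$$\int_{1/t}^\infty\sigma^{-j}u\,d\sigma=(\textrm{a polynomial in }t)+c_0\sum_l\varsigma_l^{-j}+O(t^{j+1}).$$
Comparison with \eqref{leading} identifies the leading terms.

(b), (c) Multiply \eqref{hdot} by $\sigma^{-m}$, integrate from a quiet time to $\infty$, and integrate the last term by parts. By \eqref{decay} we obtain, on extremals:
$$\HH=-\nu(t)\,\xi_0(q)+t^{-m}\sum_j(m+j)\,\nu_j\,z_{m+j-a-1}(\ZZ^0)+O(|\nu|^2t^{2M-2})+O(t^\infty).$$
With \eqref{leading}, this proves (b). Also $z_V(\ZZ)=O(|\nu|^2)+O(t^\infty)$ on extremals. Finally, suppose a tame function is $O(\epsilon^2)+O(t^\infty)$ on extremals. Taking $\epsilon=0$, and then $\epsilon$ comparable to an arbitrarily high power of $t$, we see that its value and its $\epsilon$-derivative at $\epsilon=0$ have zero Taylor series. This proves (c).
\end{proof}

\subsection{Extremals ending at a prescribed point}
Assume $\nu_M\ne0$. By Lemma \ref{expansions}(b), $\kappa=\partial_1\HH/\partial_2\HH$ is tame, locally in $\nu$. Let $\kappa_j$ be its value on the $j$-th shift, and set:
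$$\YY_{j+1}=\partial_{j+1}-\kappa_j\partial_{j+2},\qquad v_{j+1}=\YY_{j+1}\ZZ\in\R^N\qquad(j\ge0).$$
The field $\YY_{j+1}$ preserves the value of $\HH$ on the $j$-th shift, at fixed $t_j$. By uniqueness, it leaves the first $j$ steps of the model orbit unchanged. Consequently:
\begin{equation}\label{shift}
\YY_i\HH=0,\qquad v_{j+i}\textrm{ is the value of $v_i$ on the $j$-th shift}.
\end{equation}
Let $\mathcal X=[2,4]^{\mathbb N}$. Let $\mathcal L(\nu)\subset\R^N$ be the span of all the Taylor coefficients of $v_1$ at the points $(\nu,\x)$, $\x\in\mathcal X$. The next lemma says that the waiting times and the forcing together move the endpoint in every direction.

\begin{lemma}\label{transverse}
For suitable $M'$ and $\bar\jmath$, and for $\nu=\epsilon t^M$ with $\epsilon>0$ small enough:
\begin{equation}\label{span}
\mathcal L(\nu)+\mathrm{im}\,B(\nu)=\R^N.
\end{equation}
\end{lemma}
\begin{proof}
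Let $\KK\subset\mathcal F$ consist of the $\Lambda$ for which $\Lambda(g)$ has zero Taylor series. This does not depend on $M'$ or $\bar\jmath$, and $z_V\in\KK$. By Lemma \ref{expansions}(a), $\KK$ meets the span of the $z_j$ only in $0$. That span has finite codimension in $\mathcal F$, so $\KK$ has finite dimension.

Let $\pi[\delta\nu]$ be the derivative of $\pi$ at $\bar\xi=\Gamma$, $\nu=0$, in the direction $\delta\nu$. As $\epsilon\to0$, the form $\epsilon^{-1}z_V\circ B(\epsilon t^M)$ converges to:
$$\mathcal G(\delta T,\delta\nu)=\int_2^\infty\sigma^{-m}\,\pi_2[t^M]\,\pi_2[\delta\nu]\,d\sigma.$$
Consider the forms $\Lambda\circ B(0)+\mu\,\mathcal G$, with $\Lambda\in\KK+\R\Lambda_1$ and $\mu\in\R$. They make up a finite dimensional space of linear forms on $\R\times t^M\R[t]$. Choose $M'$ so that any of them that vanishes for $\deg\delta\nu\le M'$ vanishes identically. Then choose $\bar\jmath\ge m+M'$ large.

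Suppose \eqref{span} fails for a sequence $\epsilon\to0$. Write an annihilating functional as $\Lambda^\epsilon+\mu^\epsilon z_V/\epsilon$, where $\Lambda^\epsilon$ has no $z_V$ term and $|\Lambda^\epsilon|+|\mu^\epsilon|=1$. Pass to a limit $(\Lambda,\mu)\ne0$. By Lemma \ref{expansions}(b),(c) we get the identity of Taylor series:
$$\Lambda(\partial_1\ZZ^0)\,\Lambda_1(\partial_2\ZZ^0)=\Lambda(\partial_2\ZZ^0)\,\Lambda_1(\partial_1\ZZ^0).$$
Take $\x=(3,3,\dots)$. If $\Lambda(g)$ has order $j$, then $\Lambda(\partial_1\ZZ^0)/\Lambda(\partial_2\ZZ^0)\to3^{j+1}$ by \eqref{leading}. So either $\Lambda\in\KK$, or $\Lambda(g)$ and $\Lambda_1(g)$ have the same order. The same alternative applies to every $\Lambda-c\Lambda_1$, and therefore $\Lambda\in\KK+\R\Lambda_1$.

By the choice of $M'$, the form $\Lambda\circ B(0)+\mu\,\mathcal G$ vanishes for all $\delta\nu\in t^M\R[t]$. It is continuous in the $C^k$ norm of $\delta\nu/t^M$, so it vanishes for all $\delta\nu\in C_c^\infty(0,1)$. Every $\delta u\in C_c^\infty(1,\infty)$ is produced by such a $\delta\nu$: the linearization of \eqref{EL} determines $\delta\pi_2,\delta\pi_1,\delta\pi_0,\delta\nu$ from $\delta u$ by successive differentiations. For these variations, integration by parts gives:
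$$\mathcal G=\delta\Lambda_0-2^{-m}\,\pi[t^M](2)\cdot\delta\xi(2).$$
The components $T$ and $y^{(i)}(T)$ belong to $\KK$. Thus $\mathcal G$ is the derivative of an element of $\Lambda_0+\KK$, and Lemma \ref{corank} yields $\Lambda+\mu\Lambda_0\in\KK$. Since $\Lambda_0,\Lambda_1$ are independent modulo $\KK$, we get $\mu=0$. Lemma \ref{corank} now gives $\Lambda\in\R z_V$, so $\Lambda=0$. This is a contradiction.
\end{proof}

The group $G$ is now fixed. The next lemma passes from real waiting times to integer ones.

\begin{lemma}\label{rounding}
There are an arbitrarily small $\nu_*$, integers $K$ and $\omega$, and a $K$-periodic $\x_*\in(2,4)^{\mathbb N}$ with the following property. Consider a tail with $(t,\nu,\x)$ close to $(0,\nu_*,\x_*)$ in the supremum norm, and $\zeta\in\R^N$ with $|\zeta|\le t^{\omega+1}$. Then there are integers $n_i'=n_i+O(1)$, with $n_1'$ of prescribed parity, such that the tail $(t;n_1',n_2',\dots)$ satisfies:
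$$\HH'=\HH,\qquad\ZZ'-\ZZ=\zeta+B(\nu_*)\beta+O(t^\infty),\qquad|\beta|\le C|\zeta|.$$
\end{lemma}
\begin{proof}
Condition \eqref{span} is open. Let $\mathcal N$ be a small open set of $\nu$ on which it holds and $\nu_M\ne0$. Let $r$ be the largest integer such that some product $v_{i_1}\wedge\dots\wedge v_{i_r}$ has a nonzero Taylor coefficient at some point of $\mathcal N\times\mathcal X$. Let $\omega$ be the least order of such a coefficient, over all indices and points. Choose $i_1,\dots,i_r$ and $(\nu_*,\x_*)$ realizing it. By continuity in the product topology, we can take $\x_*$ periodic, with entries in $(2,4)$ and period $K\ge\max i_l$.

On a neighborhood $\BB$ of $(0,\nu_*,\x_*)$ the chosen product has norm at least $ct^\omega$. The space $L=\mathrm{span}\{v_{i_1},\dots,v_{i_r}\}$ extends continuously to $t=0$ there. Let $L_*$ be its value at $(0,\nu_*,\x_*)$.

Suppose that $\x\in\mathcal X$ and that the $j$-th shift of the tail lies in $\BB$. By \eqref{shift}, the product of the $v_{j+i_l}$ has norm at least $ct^\omega$. All products of $r$ of the $v_i$ are $O(t^\omega)$, and all products of $r+1$ are $O(t^\infty)$. So Cramer's rule gives, with constants depending on $j$:
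\begin{equation}\label{cramer}
v_i=\sum_{l=1}^rc_{il}\,v_{j+i_l}+O(t^\infty),\qquad|c_{il}|\le C,\qquad i\le j.
\end{equation}

We claim that $\mathcal L(\nu_*)\subset L_*$. Take $\nu=\nu_*$ and $\x=(x_1,\dots,x_j,\x_*)$. For small $t$ the shifts by $j,j+K,j+2K,\dots$ lie in $\BB$, and they converge to $(0,\nu_*,\x_*)$. By \eqref{cramer}, applied to each of these shifts with $j=K$, the distances between the consecutive spaces $L$ have sum $O(t^\infty)$. By \eqref{cramer} again, $v_1$ is within $O(t^\infty)$ of $L_*$. Such $\x$ are dense in $\mathcal X$, which proves the claim. Hence $L+\mathrm{im}\,B(\nu_*)=\R^N$, uniformly near $(0,\nu_*,\x_*)$.

We can therefore write $\zeta+B(\nu_*)\beta=\sum c_lv_{i_l}$, continuously in the tail, with $|\beta|\le C|\zeta|$ and $|c_l|\le Ct^{-\omega}|\zeta|\le1$. Flowing for unit time along $\sum c_l\YY_{i_l}$ produces the required change of $\ZZ$, with real entries.

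It remains to round. Let $j=0,K,2K,\dots$ in turn. Apply \eqref{cramer} to the $j$-th shift, and form the fields:
$$\YY_{j+i}-\sum_lc_{il}\,\YY_{j+K+i_l},\qquad1\le i\le K.$$
They are continuous and bounded, preserve $\HH$, and change $\ZZ$ at a rate $O(t_j^\infty)$. They move only $n_{j+1},\dots,n_{j+2K+1}$, and their components along the first $K$ of these entries form a unitriangular matrix. So a bounded combination of them brings $n_{j+1},\dots,n_{j+K}$, in unit time, to any integers within distance $2$.

Each entry is moved a bounded number of times, by $O(1)$. The ratios thus change by $O(t)$, and all the shifts used stay in $\BB$. The errors have sum $O(t^\infty)$, and we conclude by continuity in the product topology.
\end{proof}

\begin{propo}\label{open}
There is a nonempty open subset of $\R^N$ each point of which is the value of $E$ on continuum many extremals. They can be taken with $|\nu|$, $|\theta|$, $|T-\frac12|$ and $1/n_0$ as small as we wish.
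\end{propo}
\begin{proof}
Take $\nu_*,K,\omega,\x_*,C$ from Lemma \ref{rounding}, and $\delta>0$ with $C\delta\le\frac12\,5^{-K(\omega+1)}$. By \eqref{C1}, the differential of $E$ in $(T,\nu)$ is within $\delta$ of $B(\nu_*)$ when $n_0$ is large and $(\theta,T,\nu)$ is near $(0,\frac12,\nu_*)$.

Start from $(0,\frac12,\nu_*)$ and an itinerary whose ratios are within $O(1/n_0)$ of $\x_*$. Put $\epsilon_j=(5^{-jK}/(2\tau n_0))^{\omega+1}$, and let the target $E_*$ be any point within $\epsilon_0$ of the initial value of $E$.

Suppose that $|E-E_*|\le\epsilon_j$ at stage $j$, and let $t=1/\sigma_{jK}$. Then $\epsilon_j\le t^{\omega+1}$ and $t=O(2^{-jK}/n_0)$. Apply Lemma \ref{rounding} to the tail at $\sigma_{jK}$, with $\zeta=E_*-E$, and then Lemma \ref{replace}. The new value of $E-E_*$ is $B(\nu_*)\beta+O(t^\infty)$. Now subtract $\beta$ from $(T,\nu)$. The error becomes at most $C\delta\epsilon_j+O(t^\infty)$. This is at most $\epsilon_{j+1}$, for all $j$, if $n_0$ is large.

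Over the whole process $n_i$ changes finitely many times, by $O(i)$ in total. So the ratios, and also $\theta,T,\nu$, change by $O(1/n_0)$, and the hypotheses remain valid. In the limit we get an extremal with $E=E_*$.

The entry $n_{jK+1}$ is final after stage $j$, and its parity is at our disposal. An extremal determines the sums $n_i+n_{i+1}$, and $n_0$ is fixed. So different sequences of parities give different extremals.
\end{proof}

In particular the functions \eqref{coordinates} identify $G$ with all of $\R^{N-1}$.

\section{The topology of the admissible-path space}\label{sec:paths}
\subsection{Paths with bounded energy}
Fix an extremal $\gamma$, with $|\nu|$, $|\theta|$ and $1/n_0$ small. Let $p$ be its endpoint, $\ell$ its length and $s=\ell^2/2$ its energy. Extend its function $y$ to an element of $C_c^{2k+2}(\R)$ vanishing for $t\le0$.

For $\tilde\gamma\in\xps$, with coordinates $t(r),\tilde y_i(r)$, $r\in[0,1]$, put:
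$$\Delta_i=\tilde y_i-y^{(i)}(t),\qquad\rho=\max_{i\le2}\max_r|\Delta_i|,\qquad\beta=\int_0^1\max(-t',0)\,dr.$$
Thus $\beta$ is the total backward motion of $\tilde\gamma$. The $\Delta_i$ vanish at both ends, and $d\Delta_i=\Delta_{i+1}dt$ for $i<k$. The following lemma replaces $\tilde\gamma$ by a graph, with a very small error.

\begin{lemma}\label{straighten}
We have $\beta\le C\rho$. Moreover there is a function $\hat y$, bounded in $W^{3,\infty}$ independently of $\tilde\gamma$, such that:
$$|\hat y^{(i)}(t(r))-\tilde y_i(r)|\le C\rho^{k-3}\quad(i\le2,\ r\in[0,1]),\qquad|\mathcal A(\hat y)-\mathcal A(y)|\le C\rho^{k-3}.$$
\end{lemma}
\begin{proof}
Let $\chi(t)=\arctan y^{(k+1)}(t)$, so that $\cos\chi\ge c>0$. The speed of $\tilde\gamma$ is at least $|t'|\cos\chi+\tilde y_k'\sin\chi$. Integrating, and then integrating by parts $k+1$ times, we get:
$$\ell\ge2c\beta+\ell+\int\sin\chi\,d\Delta_k=2c\beta+\ell+(-1)^{k+1}\int(\sin\chi)^{(k+1)}\Delta_0\,dt.$$
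This proves $\beta\le C\rho$.

For each constant $t_*$, along an admissible curve we have:
\begin{equation}\label{taylor}
d\sum_{j=0}^{k-i}\tilde y_{i+j}\frac{(t_*-t)^j}{j!}=\frac{(t_*-t)^{k-i}}{(k-i)!}\,d\tilde y_k.
\end{equation}
The same identity holds with $\Delta$ in place of $\tilde y$. Between two instants at which $t=t_*$ we have $|t-t_*|\le\beta$. So the values of $\tilde y_3$ at these instants differ by $O(\beta^{k-3})$.

Let $\hat y'''(t_*)$ be the value of $\tilde y_3$ at the first such instant, and let $\hat y$ have zero $2$-jet at $0$. Then $\tilde y_3=\hat y'''(t)+O(\beta^{k-3})$ along the curve. For every bounded Borel function $g$ we have $\int_0^rg(t)\,t'\,dr=\int_0^{t(r)}g$. Applying this three times gives the estimates for $i=2,1,0$. Applying it to the integrand of \eqref{action} gives the last estimate, because the integral of that integrand along $\tilde\gamma$ is determined by the endpoint $p$.
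\end{proof}

Let $\hat\xi$ and $\hat P$ correspond to $\hat y$, and set:
$$\eta=\hat\xi-\xi,\qquad\psi=\hat P-P,\qquad Q=\int_{1/T}^\infty\sigma^{-m}\psi^2\,d\sigma<\infty.$$
For small $\rho$, Lemma \ref{straighten} gives $|\eta|\le C\rho\,\sigma^a$ and $|\eta(1/T)|\le C\rho^{k-3}$. By Lemma \ref{linear} and \eqref{decay}, there are $c_1,C_0>0$, depending only on $f$ and $m$, with the following property. If $\sup|\eta|+\int|\eta|\le2c_1$ on $[1/T,S]$, then on this interval:
\begin{equation}\label{shadow}
|\eta(\sigma)|\le C_0\,\sigma^{m/2+1}\big(|\eta(1/T)|+\sqrt Q\big)+C_0\,e^{-\lambda(S-\sigma)}|\eta(S)|.
\end{equation}

\begin{lemma}\label{defect}
If $\rho$ is small, then $Q\le C\rho^{k-3}$.
\end{lemma}
\begin{proof}
We may assume $\rho>0$. Write $\dot\eta=X'(\xi)\eta+(\psi+R)\mathbf e_2$, with $|R|\le C(|\eta|^2+|\eta|^d)$. By \eqref{EL}, the derivative of $\sigma^{-m}\pi\cdot\eta$ is $\sigma^{-m}(\pi_2(\psi+R)-\nu\eta_0)$. Hence:
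$$\mathcal A(\hat y)-\mathcal A(y)=\tfrac12Q-T^m(\pi\cdot\eta)(1/T)-\int_{1/T}^\infty\sigma^{-m}\pi_2R\,d\sigma.$$
Take $S=\rho^{-1/(a+2)}$. On $[1/T,S]$ we have $|\eta|\le CS^{-2}$, so \eqref{shadow} holds. By \eqref{decay}, the part of the last integral over $[1/T,S/2]$ is at most $C_1|\nu|Q+C\rho^{k-3}$, with $C_1$ independent of $\gamma$. On $[S/2,\infty)$ the integrand is $O(\sigma^{1-m-M+ad})=O(\sigma^{-M})$. This part contributes $O(S^{1-M})=O(\rho^{k-1})$. For small $|\nu|$ the term $C_1|\nu|Q$ is absorbed by $\frac12Q$.
\end{proof}

\begin{propo}\label{isolated}
Every neighborhood of $\gamma$ in $\xps$ contains a set $\UU\ni\gamma$ at positive uniform distance from $\xps\setminus\UU$. In particular $\{\gamma\}$ is a connected component of $\xps$.
\end{propo}
\begin{proof}
Choose $R_0>1$ such that $f\ge\xi_2^2$ for $\xi_2\ge R_0$. Call a point \emph{escaping} if its forward orbit enters $\{\xi_2>R_0+1\}$. This is an open condition. If $\hat\xi$ is in that region at a time $\sigma$ and $\int_\sigma^{\sigma+1}|\hat P|<1$, then $\hat\xi_2$ blows up before $\sigma+1$. This is impossible, since $\hat y\in W^{3,\infty}$.

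By Lemma \ref{ode}(c), the local strong unstable fiber of $q$ contains arbitrarily short arcs $A\ni q$ with both ends escaping. Fix one. Then fix a small $\delta>0$ such that the points of the fiber outside $A$ and within $2\delta$ of $A$ are escaping. For a quiet time $S$ of $\gamma$ and $j=1,2$, let $\UU_S^j\subset\xps$ be defined by:
$$\rho\le jS^{3-k},\qquad\sup_{[1/T,S]}|\eta|+\int_{1/T}^S|\eta|\le jc_1,\qquad\mathrm{dist}(\hat\xi(S),A)\le j\delta.$$
Since $\xi(S)\to q$, we have $\gamma\in\UU^1_S$ for large $S$. We claim that $\UU_S^2=\UU_S^1$ for large $S$.

Let $\tilde\gamma\in\UU_S^2$. By Lemma \ref{defect} and \eqref{constants}, $Q\le CS^{-m-2a-2}$. So \eqref{shadow} becomes:
\begin{equation}\label{improved}
|\eta(\sigma)|\le CS^{-a}+C_0\,e^{-\lambda(S-\sigma)}(\mathrm{diam}\,A+3\delta).
\end{equation}
If $A$ and $\delta$ are small, this gives the second condition with $j=1$.

Next we bound $\Delta_i$ for $i\le2$. Where $1/S\le t\le T$, Lemma \ref{straighten} and \eqref{improved} give:
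$$|\Delta_i|\le Ct^{a-4}|\eta(1/t)|+C\rho^{k-3}\le CS^{4-a}.$$
Where $t\le1/S$, integrate \eqref{taylor} for $\Delta$ from the initial point. Where $t\ge T$, integrate it from the final point. In both cases $|\Delta_i|\le C(1/S+\beta)^{k-2}\le CS^{2-k}$. This gives the first condition with $j=1$.

For the third condition, take any sequence of curves in $\UU_S^2$ with $S\to\infty$. On every bounded interval $\hat P(S+\cdot)\to0$ in $L^1$. So a subsequence of $\hat\xi(S+\cdot)$ converges to a solution of $\dot\xi=X(\xi)$, on its maximal interval of existence. By \eqref{improved}, the value of this solution at $0$ lies on the local strong unstable fiber of $q$. It is within $2\delta$ of $A$, and it is not escaping, by the first paragraph. Hence it lies in $A$. The claim follows.

Now take a curve in $\UU_S^1$, and another curve of $\xps$ at a small uniform distance $\epsilon$ from it. By Lemma \ref{straighten}, their functions $\hat\xi$ differ on $[1/T,S]$ by at most $CS^a(\epsilon+S^{-(k-3)^2})$. So for large $S$, and $\epsilon$ small depending on $S$, the second curve lies in $\UU_S^2=\UU_S^1$. Thus $\UU_S^1$ is at positive uniform distance from its complement.

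It remains to see that $\UU_S^1$ shrinks to $\gamma$ in $L^2$. Consider a sequence in $\xps$ with $\rho\to0$. Any weak limit has $\rho=\beta=0$. For the limit curve $t$ is monotone, $\Delta_0,\dots,\Delta_{k-1}$ vanish, and $\Delta_k=0$ for almost every $t$. Its plane projection therefore contains the graph of $y^{(k)}$, which has length $\ell$. Its energy is at most $\ell^2/2$, so it is $\gamma$. Finally, $J\le J(\gamma)$ along the sequence, so the convergence is strong.
\end{proof}

\begin{teo}\label{components}
There are a nonempty open set $U\subset G$ and a nonempty bounded open interval $I$ such that $\xps$ has continuum many connected components for all $p\in U$ and $s\in I$.
\end{teo}
\begin{proof}
Choose $U$ and $I$ so that $(p,\sqrt{2s})$ lies in the open set of Proposition \ref{open}, and apply Proposition \ref{isolated}.
\end{proof}

We take the parameters in Proposition \ref{open} so small that all these extremals lie in the neighborhood of $\gamma_\Gamma$ where $F'$ is a submersion.

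\subsection{The number of geodesics}
We first show that local minimizers are generically normal. For related arguments see \cite{Rifford}.

\begin{lemma}\label{normal}
For almost every $p\in G$, every local minimizer of $J|_{\Omega_p}$ at which $F'$ is a submersion is a nondegenerate geodesic, and hence a strict local minimum.
\end{lemma}
\begin{proof}
Let $\mathcal O$ range over the closures of a countable base of balls in $L^2$. By weak compactness, $j_{\mathcal O}(p)=\inf\{J(\gamma)\mid\gamma\in\mathcal O\cap\Omega_p\}$ is lower semicontinuous.

Suppose that a minimizer $\gamma$ as in the statement, with endpoint $p=(p',z)$, is not normal. It realizes $j_{\mathcal O}(p)$ in the interior of some $\mathcal O$, and there is $v\in\ker d_\gamma F$ with $dJ(v)<0$. Take an analytic arc $\gamma_\epsilon$ in the manifold $\{F'=p'\}$ with velocity $v$ at $\gamma$. By local minimality $z_V(\gamma_\epsilon)-z$ is not identically zero, and it vanishes to order at least two. So, for some sign and some integer $n$:
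$$j_{\mathcal O}(p',z\pm\delta)\le j_{\mathcal O}(p',z)-\sqrt\delta/n<\infty\qquad\textrm{for all }0<\delta<1/n.$$
For fixed $\mathcal O$, sign and $n$, these points $p$ form a Borel set. Two of them with the same $p'$, at distance less than $1/n$, satisfy $|z_1-z_2|\le n^2|j_{\mathcal O}(p_1)-j_{\mathcal O}(p_2)|^2$. So the set meets each vertical line in Hausdorff dimension at most $\frac12$, and it is null by Fubini's theorem.

Discard also the critical values of the exponential map, which form a null set by Sard's theorem. Every normal geodesic ending at a regular value is nondegenerate \cite[Chapter 8]{ABB}.
\end{proof}

\begin{teo}\label{geodesics}
For almost every $p\in U$, the energies of the nondegenerate geodesics that are strict local minima of $J|_{\Omega_p}$ are dense in $I$.
\end{teo}
\begin{proof}
Take $p$ as in Lemma \ref{normal}, $s\in I$, and an extremal $\gamma\in\Omega_p$ with energy $s$. A set $\UU$ from Proposition \ref{isolated} is compact for uniform convergence, so $J$ has a minimum point $\gamma_\UU$ on it. Since $\UU$ is open in $\xps$, this is a local minimizer on $\Omega_p$. As $\UU$ shrinks, $\gamma_\UU\to\gamma$ in $L^2$. So Lemma \ref{normal} applies to $\gamma_\UU$, and $J(\gamma_\UU)\to s$.
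\end{proof}

\subsection{Higher Betti numbers}
We use two general facts.

(i) Given $\gamma\in\Omega_p$ and $\epsilon>0$, every curve of $\Omega_p$ close enough to $\gamma$ is joined to it by a path in $\Omega_p^{J(\gamma)+\epsilon}$. Indeed, compress both controls to a slightly shorter time interval and interpolate linearly. In the remaining time, correct the endpoint by a continuous local section of $F$ vanishing at $e$. Such a section is given by products of commutators.

(ii) A finite partition of $\xps$ into sets at positive uniform distance extends to a partition of $\Omega_p^{s+\delta}$ into open sets, for small $\delta$. This follows from the compactness of the sublevel sets for uniform convergence.

\begin{teo}\label{betti}
In $G^{i+1}$ we have $b_i(\xps)=\infty$ for almost every $p\in U^{i+1}$ and every $s\in(i+1)I$.
\end{teo}
\begin{proof}
Let $p=(p_0,\dots,p_i)$, with each $p_j$ as in Lemma \ref{normal}, and let $s=(i+1)s_*$. The space $\xps$ is the subset $\{\sum J\le s\}$ of $\prod\Omega_{p_j}$.

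Strict local minima are countable. So, in each factor and at each level in $I$, some extremal $\gamma$ is not a local minimizer. The curves $\gamma_\UU$ of the previous proof then have energy strictly below that level, and they converge to $\gamma$. Infinitely many of them are pairwise separated by sets $\UU$.

For $1\le j\le i$, pick two such curves $\alpha_j^\pm\in\Omega_{p_j}^{s_*}$. Let $d_j$ be the infimum of the levels at which they are joined by a path. By (ii), $d_j>s_*$. By (i), we can take $d_j$ so close to $s_*$ that $s_0=s-\sum d_j\in I$. Given $n$, pick pairwise separated curves $\alpha^0,\dots,\alpha^n\in\Omega_{p_0}^{s_0}$ with energy less than $s_0$. By (i), we can assume that $\alpha^0$ is joined to each $\alpha^l$ at a level less than $s_0+\min_j(d_j-s_*)$.

Take $\delta>0$ small, and join $\alpha_j^-$ to $\alpha_j^+$ at the level $d_j+\delta$. The product of these $i$ paths with the path from $\alpha^0$ to $\alpha^l$ is a cube of dimension $i+1$. Its boundary $C_l$ lies in $\xps$.

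By (i) and Tietze's theorem, there is a continuous $\varphi_j:\Omega_{p_j}\to\R$ with values $\pm1$ on $\{J\le d_j-\delta\}$ and $\varphi_j(\alpha_j^\pm)=\pm1$. By (ii), there is a continuous $\varphi^l:\Omega_{p_0}\to\R$ with values $\pm1$ on $\{J\le s_0+i\delta\}$, equal to $1$ at $\alpha^l$ and to $-1$ at the other chosen curves. The map $(\varphi^l,\varphi_1,\dots,\varphi_i)$ has no zero on $\xps$. For $1\le l,l'\le n$, its degree on $C_{l'}$ is $1$ if $l=l'$ and $0$ otherwise. So the cycles $C_1,\dots,C_n$ are independent in homology.
\end{proof}

\appendix
\section{Construction of the equation}\label{app:ode}
\begin{proof}[Proof of Lemma \ref{ode}]
Put $r=\xi_0^2+\xi_1^2-1$ and $v=\xi_0+\xi_2$. Near the circle $O=\{r=v=0\}$ take $f_0=-\xi_1-v+2\xi_1r$. Then:
$$\dot r=2\xi_1v,\qquad\dot v=2\xi_1r-v,\qquad\tfrac d{d\sigma}(r^2-v^2)=2v^2.$$
The monodromy preserves the cone $r\ge|v|$ and strictly increases $r^2-v^2$, so it has an eigenvalue $\mu_+>1$. Its determinant is $e^{-2\pi}$. This gives (a).

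Take three distinct backward half-orbits in $W^u_{\rm loc}(O)\setminus O$, the first two on opposite sides of $O$, and a forward half-orbit in $W^s_{\rm loc}(O)\setminus O$. Extend the first two functions $u$ smoothly so that they end as $e^\sigma$ and $e^{2\sigma}$. Join the third to the fourth, choosing the middle part so that $c_0\ne0$. After a generic perturbation of the compact middle parts, the three curves $(u,\dot u,\ddot u)$ are injectively immersed and disjoint from each other and from $O$. Indeed, each failure imposes three conditions on at most two parameters.

So there is a smooth $f_1$, equal to $f_0$ near $O$, for which these three functions are solutions. For a large $R$ we can also assume $f_1\ge1$ on the part of the positive octant where $|\xi|\ge R-1$.

Along the homoclinic orbit, let $\eta$ be a solution of the variational equation that is tangent to $W^u(O)$ and independent of $X$. Let $\pi\ne0$ be an adjoint solution annihilating $TW^s(O)$. Transversality means $\pi\cdot\eta\ne0$. Consider a perturbation $\delta f$ that vanishes on the orbit and is supported near one of its points. To first order it changes $\pi\cdot\eta$ by $\int\pi_2\,d(\delta f)\eta$. By the adjoint equation, $\pi_2$ does not vanish on any interval. So we can achieve transversality.

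Finally, approximate $f_1$ in $C^1$ on $\{|\xi|\le R+2\}$ by a polynomial $f_2$, and set $f=f_2+(|\xi|/(R+1))^d$ with $d$ even and large. Then $f$ is $C^1$-close to $f_1$ on $\{|\xi|\le R\}$, so (a) and (b) persist. Each side of $W^u(O)$ still contains an orbit that enters the part of the open octant where $|\xi|>R-1$. There $f\ge\frac12$, so the orbit stays in this region and $\xi_2\to\infty$.
\end{proof}

\section{The first variation along the homoclinic orbit}\label{app:variation}
\begin{proof}[Proof of Lemma \ref{corank}]
Let $\mathcal R=\R[\sigma^{\pm1},\xi]$. We first show that an element $\sum\sigma^je_j(\xi)$ of $\mathcal R$ that vanishes on an arc of $(\sigma,\Gamma(\sigma))$ is zero. By analyticity it vanishes on the whole curve. For fixed $\sigma$, the points $\Gamma(\sigma+n\tau)$ lie on an analytic strong stable fiber, at distance comparable to $\mu_-^n$ from $O$. If some $e_j$ did not vanish on this fiber, then among those with the least vanishing order the one with the largest $j$ would dominate the sum. So all the $e_j$ vanish on $W^s(O)$. By the inclination lemma \cite{KH}, infinitely many sheets of $W^s(O)$ accumulate on $W^s_{\rm loc}(O)$. Every line in some open set of lines then meets $W^s(O)$ infinitely often, and so $e_j=0$.

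Write $\Lambda=\int W\,dt+c\,\ell+(\textrm{terms in }T,y^{(i)}(T))$. Its Euler--Lagrange expression vanishes along $y_\Gamma$. On solutions of $P=0$, the Euler--Lagrange expression of $W$ is an element of $\mathcal R$, and $y^{(k+1)}$ is a nonconstant polynomial $w(t,\xi)$. The Euler--Lagrange expression of $\ell$ is $\pm(w/\sqrt{1+w^2})^{(k+1)}$, which is $\sqrt{1+w^2}$ times a rational function. It is not zero along $y_\Gamma$, because $w=\pm t^{a-2k-2}(u^{(k+1)}+O(t))$ changes sign infinitely often. If $c\ne0$, the first paragraph would make $1+w^2$ the square of a polynomial, which is impossible. So $c=0$.

By the definition of $\VV_0$, there is a polynomial $\varrho$ in $1/t$ such that $W-\varrho V$ is affine in $y_3$. Write $(W-\varrho V)\,dt=(R+A_2P)\,d\sigma$ with $R,A_2\in\mathcal R$. The Euler--Lagrange expression of $\varrho V$ vanishes on solutions. Set:
$$\vartheta_i=d\xi_i-X_i\,d\sigma,\qquad\alpha=R\,d\sigma+\sum_{i=0}^2A_i\vartheta_i,\qquad\tilde X=\partial_\sigma+X,$$
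where $X_i$ now denotes a component of $X$. The coefficient of $\vartheta_i$ in $\iota_{\tilde X}d\alpha$ is $\tilde XA_i+(X'^TA)_i-\partial R/\partial\xi_i$. Choose $A_1$ and then $A_0$ in $\mathcal R$ so that it vanishes for $i=2,1$. For $i=0$ it is then the Euler--Lagrange expression, up to sign, and it vanishes by the first paragraph. Hence $d\alpha$ is invariant under the flow of $\tilde X$, and it is determined by its restrictions to the slices $\{\sigma=\textrm{const}\}$.

At a point of $O$, the period map acts on $2$-vectors with eigenvalues $\mu_-,\mu_+,\mu_-\mu_+$. These are positive and different from $1$, while the coefficients of $d\alpha$ are Laurent polynomials in $\sigma$. So $d\alpha$ vanishes over $O$. Along $\Gamma$ it is therefore $O(\sigma^C\mu_-^{\sigma/\tau})$, whereas the flow expands $2$-vectors by $O(\mu_+^{\sigma/\tau})$. Since $\mu_-\mu_+<1$, invariance forces $d\alpha=0$ along $\Gamma$, and hence everywhere.

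Thus $W=\varrho V+D\Theta$, with $\Theta\in\R[t^{\pm1},y_0,y_1,y_2]+\R\log t$. The Euler--Lagrange expression of $t^{-l}V$ is $t^{-l}(c'y_0^{2d-1}+O(t))$ with $c'\ne0$, while that of $W$ is a polynomial. So $\varrho$ is constant. Then $D\Theta$ is a polynomial, and by inspection of the leading pole so is $\Theta$. By our choice of basis, $W=\varrho V$. Finally, $z_V$ has zero derivative at $y_\Gamma$, and $T$ and the terminal jet can be varied freely. So the remaining terms of $\Lambda$ vanish.
\end{proof}

\section{Center manifolds and the scattering map}\label{app:scattering}
We use the following form of the center manifold theorem; see \cite{Fenichel} and \cite[Chapter 5]{SSTC}. Near a fixed point of a smooth diffeomorphism, and for each finite $r$, there are $C^r$ coordinates $(c,\alpha,\beta)$ that straighten the center-stable and center-unstable manifolds and their strong foliations. In these coordinates the map satisfies:
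\begin{equation}\label{fenichel}
c'=R(c)+O(|\alpha||\beta|),\qquad|\alpha'|\le\mu|\alpha|,\qquad|\beta|\le\mu|\beta'|\qquad(\mu<1).
\end{equation}

\begin{proof}[Proof of Proposition \ref{scattering}]
Consider the return map to $\Sigma$ of the system \eqref{EL}, with $Z$ and $\nu$ adjoined. The points $\xi=q$, $\pi=0$, $t=0$ are fixed, with hyperbolic multipliers $\mu_\pm$ and $\mu_\pm^{-1}$. On a center manifold we take the coordinates $c=(t,h,Z,\nu)$. Translation invariance in $Z$ and compactness in $\nu$ make the estimates uniform. By \eqref{hdot}, the increment of $(t,h,Z)$ under $R$ has the form stated for $Y$.

Linearize the system along $(\Gamma,\pi=0,t=0)$. Consider a solution that decays exponentially at one end and grows subexponentially at the other. Then $\delta t$, $\delta Z$ and $\delta\nu$ vanish. The splitting along $\Gamma$ gives $\delta\pi=0$, and then $\delta\xi\in\R X$. So the strong unstable fiber is transverse to the center-stable manifold, and the strong stable fiber is transverse to the center-unstable manifold. The intersection of these two manifolds therefore projects diffeomorphically to the center manifold along either foliation. Composing one projection with the inverse of the other gives the scattering map $\mathcal S$ of an excursion, as in \cite{DLS, GT}. The derivatives of $t,h,Z$ along the system vanish on $\{t=0\}$, and vanish to second order on $\{t=0,\pi=0\}$. Hence $\mathcal S=\mathrm{id}+tO_1$.

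The Taylor series of $R$ and $\mathcal S$ at $t=h=0$ do not depend on $r$ or on the choices made. Indeed, an orbit of $R$ starting at distance $\epsilon$ from $\{t=h=0\}$ stays in the chart for a number of steps much larger than $\log(1/\epsilon)$. By \eqref{fenichel}, two choices of the invariant manifolds and foliations then agree up to $O(\epsilon^\infty)$.

The operator $R^*-1$ raises the order in $t$ of a formal series. So $\log R^*$ is a formal vector field whose time-one map is $R$, as in \cite{Takens}. Using Borel's lemma, we take for $Y$ and $\mathcal S$ smooth representatives of these series, of the stated form.

Between $\sigma_{i-1}$ and $\sigma_i$, an extremal makes $2n_i$ turns and one excursion, with $n_i$ comparable to $1/t$. It also stays near $O$ for a comparable number of turns before and after. By \eqref{fenichel}, the following quantities are exponentially small in $1/t$: the product $|\alpha||\beta|$ at each turn, $\alpha$ just before the excursion, $\beta$ just after it, and both $\alpha$ and $\beta$ at the quiet times. The last statement gives (b).

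The others show that $c$ follows $R^{n_i}\circ\mathcal S\circ R^{n_i}$, with an exponentially small error at each step. Where $|h|\le Ct$, the map $\phi^1$ differs from $R$ by $O(t^{r-1})$ and has Lipschitz constant $1+O(t)$. The accumulated error is therefore $O(t^{r-2})$. Since $r$ is arbitrary, this proves (a).

For $\nu=0$ the subspace $\{\pi=0\}$ is invariant. On it, $\xi$ follows $X$ independently of $(t,Z)$, while $1/t$ increases at unit speed. This gives (c).
\end{proof}

\end{document}
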